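# Degrees of maps of character varieties and volume rigidity at infinity in every rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Dunfield [D] showed that a generic character on the geometric component of the $\mathrm{PSL}_2\mathbb C$ character variety of a one-cusped hyperbolic 3-manifold is determined by its restriction to the boundary. Theorem 3.1 below establishes this for $\mathrm{PSL}_n\mathbb C$, for every $n$, and for hyperbolic 3-manifolds with boundary of any genus.

The proof rests on a form of volume rigidity that applies to divergent sequences of representations. For manifolds of finite volume this is Theorem 5.1, which settles a conjecture of Guilloux [Gu]. It also shows that a representation running off to infinity loses a definite amount of volume, and that this amount does not depend on the manifold.

I start with the setting. Put $G=\mathrm{PSL}_2\mathbb C$ and $H=\mathrm{PSL}_n\mathbb C$, and let $\pi\colon G\to H$ be the irreducible representation. Throughout, $M$ is a compact, connected, oriented 3-manifold with interior $\Gamma\backslash\mathbb H^3$, where $\Gamma\subset G$ is nonabelian, geometrically finite, and without rank one cusps. Every compact oriented hyperbolizable 3-manifold with nonabelian fundamental group has this form.

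The *geometric representation* is $\iota=\pi|_\Gamma$. Its character lies on a unique irreducible component $X_n^0(M)$ of the $H$-character variety $X_n(M)$. Write $X_n(\partial M)$ for the product of the character varieties of the boundary components.

**Theorem 3.1.** *If $\partial M\neq\emptyset$, then for every $n\ge2$ the restriction map $i^*\colon X_n^0(M)\to X_n(\partial M)$ is a birational isomorphism onto its image.*

For example, let $M$ be the exterior of a hyperbolic link in $S^3$. On the geometric component in any rank, the trace of every element of $\pi_1M$ is then a rational function of peripheral traces (Corollary 3.2).

For $n=2$, Klaff and Tillmann [KT] extended Dunfield's theorem to several cusps, and Agol and Vargas Pallete [AV] treated convex cocompact manifolds. These arguments apply volume rigidity to a Zariski dense set of characters coming from closed manifolds or orbifolds. For $n\geq3$ the characters supplied by hyperbolic Dehn filling all factor through $\pi$, so they are not Zariski dense. Guilloux showed that in finite volume Theorem 3.1 would follow from a conjecture about volume, which I turn to now.

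Let $N=\binom{n+1}{3}$. When $M$ has finite volume, each $\rho\colon\Gamma\to H$ has a volume $\mathrm{vol}(\rho)$. Bucher, Burger and Iozzi [BBI] proved that $\mathrm{vol}(\rho)\le N\,\mathrm{vol}(M)$, with equality only for conjugates of $\iota$. Since $X_n(M)$ is not compact, this leaves open whether the maximum can be approached at infinity. Guilloux conjectured that on $X_n^0(M)$ it cannot.

**Theorem 5.1.** *For each $n\ge2$ there is $\epsilon_n>0$ such that the following hold for every $M$ of finite volume.*

1. *The representations with $\mathrm{vol}(\rho)\ge N\,\mathrm{vol}(M)-\epsilon_n$ can all be conjugated into one compact subset of $\mathrm{Hom}(\Gamma,H)$.*
2. *If $\mathrm{vol}(\rho_k)\to N\,\mathrm{vol}(M)$, then suitable conjugates of the $\rho_k$ converge to $\iota$.*

Francaviglia and Savini [FS] proved part (2) for $n=2$, using natural maps and the negative curvature of the target. Savini [Sa] proved it for all $n$ for the reflection lattice of the regular ideal tetrahedron. To my knowledge the general case was open.

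In infinite volume only differences of volumes make sense. Two representations that agree on $\partial M$ have a relative volume $v(\rho,\rho')$, which plays the role of $\mathrm{vol}(\rho)-\mathrm{vol}(\rho')$. Theorem 3.1 is deduced from the following statement.

**Theorem 4.1.** *Suppose that $\rho_k\to\iota$, that $\rho_k'$ agrees with $\rho_k$ on $\partial M$, and that $\limsup v(\rho_k,\rho_k')\le0$. Then suitable conjugates of the $\rho_k'$ converge to $\iota$.*

Here is the plan of the proofs. The smearing argument of Gromov and Thurston [Th], whose application to representations is due to Goldman and is presented in [D], shows that a representation of nearly maximal volume sends most regular tetrahedra to nearly maximal quadruples of flags. Each such quadruple is close to a standard one after moving it by an element of $H$. The difficulty is that these elements could vary wildly from one tetrahedron to the next.

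The tessellation by regular ideal tetrahedra compares the elements attached to tetrahedra that differ by a Möbius map with coefficients in $\mathbb Q(\sqrt{-3})$. Among these maps are rotations that generate a dense subgroup of $\mathrm{SO}(3)$. By a theorem of Bourgain and Gamburd [BG] this subgroup has a spectral gap, which forces the elements to be nearly constant. The resulting statement, Theorem 6.1, mentions no discrete group. That is why the constant $\epsilon_n$ is uniform and why infinite volume can be handled.

Propagation along the tessellation is used in [Th], [BBI] and [Sa]. Using a spectral gap to show that an almost invariant map is almost constant is a familiar device in ergodic theory; see for instance [BIS].

The results concern the character variety half of [D], and give nothing new about cyclic surgery. I also do not reach the simple groups of types $D$, $E$ and $F$, for which I know no sharp volume inequality.

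Section 2 collects background and four lemmas. Sections 3, 4 and 5 prove Theorems 3.1, 4.1 and 5.1. Section 6 proves Theorem 6.1 and uses only Section 2.2.

## 2. Character varieties and volume

### 2.1 Basics

Call a representation into $H$ *good* if it is irreducible and has trivial centralizer. Goodness is a Zariski open condition. The group $H$ acts freely and properly on good representations, and they form a principal bundle over an open subset of the character variety [JM].

Nonabelian subgroups of $\Gamma$ are Zariski dense in $G$, so $\pi$ is good on them. This applies to $\Gamma$ itself. It also applies to the image of each boundary component of genus at least two, since that image is the nonabelian fundamental group of the associated compression body.

Each torus $S\subset\partial M$ is a cusp. Fix a nontrivial $\gamma_S\in\pi_1S$. Then $\iota(\gamma_S)$ is unipotent with one Jordan block.

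Menal-Ferrer and Porti [MP] proved that the character of $\iota$ is a smooth point of the character variety, and that the map
$$H^1(M;\mathrm{Ad}\,\iota)\to H^1(\partial M;\mathrm{Ad}\,\iota)\quad\text{is injective.}\tag{1}$$
They work in $\mathrm{SL}_n\mathbb C$, which makes no difference near a lift of $\iota$.

Two representations *agree on $\partial M$* if their restrictions to each boundary component are conjugate. A *gluing* is an isomorphism of their flat bundles over $\partial M$.

### 2.2 Flags

Let $\mathcal F$ be the variety of complete flags $F^1\subset\dots\subset F^n=\mathbb C^n$, with a fixed Riemannian metric, and put $F^0=0$. View $\mathbb C^n$ as the dual of the space of binary forms of degree $n-1$. For $\xi\in S^2=\mathbb P^1$, let $V(\xi)^j$ be the annihilator of the forms vanishing to order $j$ at $\xi$. This defines the Veronese map $V\colon S^2\to\mathcal F$, which is $\pi$-equivariant.

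If $F_0,F_1$ are transverse and $F_2^1$ is generic, the lines $F_0^j\cap F_1^{n+1-j}$ and $F_2^1$ form a projective frame. I call it the *frame* of $(F_0,F_1,F_2)$. It varies continuously, it is defined for the $V$-images of three distinct points, and $H$ acts simply transitively on frames. This gives:

**Lemma 2.1.** *Let $\xi_0,\xi_1,\xi_2$ be distinct. If triples of flags $A_k$ and $h_kA_k$ both converge to $(V\xi_0,V\xi_1,V\xi_2)$, then $h_k\to1$.*

Let $D$ denote the signed volume of an ideal tetrahedron. Its maximum $v_3$ is attained exactly at the positively oriented regular ones. Fix one such, $T=(\xi_0,\dots,\xi_3)$, with vertex set $\{\infty,0,1,\omega\}$, where $\omega=e^{\pi i/3}$.

Given four flags and $J=(j_0,\dots,j_3)\in\{0,\dots,n-1\}^4$, put $W_J=\sum_iF_i^{j_i}$. Call $J$ *active* if the images of the $F_i^{j_i+1}$ in $\mathbb C^n/W_J$ are four distinct coplanar lines. These lines determine an ideal tetrahedron, with cross-ratio $z_J$ and volume $D(z_J)$. Define
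$$B(F_0,\dots,F_3)=\sum_{J\text{ active}}D(z_J).$$
This function was introduced by Goncharov for generic flags and extended to all flags in [BBI]. There it is shown to be a bounded, alternating, $H$-invariant Borel cocycle on all of $\mathcal F^4$ that represents the Borel class.

A quadruple is *generic* if $\dim W_J=|J|$ whenever $|J|=\sum j_i\le n$. For generic quadruples the active $J$ are the $N$ indices with $|J|=n-2$, so $B$ is continuous at them. The $V$-image of four distinct points is generic. Each of its $z_J$ equals the cross-ratio of the four points, as one sees by dividing forms by their prescribed zeros. Hence $B\circ V=N\,D$.

The *deficiency* of a quadruple is $\delta=Nv_3-B$. Both $B$ and $\delta$ extend to quadruples of probability measures on $\mathcal F$ by integrating against the product measure. The next lemma is close to results in [BBI] and [Sa], and I include a proof.

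**Lemma 2.2.** *We have $\delta\ge0$. If a sequence of quadruples has deficiency tending to $0$, then after translation by elements of $H$ it converges to $V(T)$.*

*Proof.* If a subspace $U$ has codimension $m$, a flag $F$ has exactly $m$ *jumps* modulo $U$, meaning indices $j$ with $F^{j+1}\not\subset U+F^j$. Give the jumps *ranks* $0,\dots,m-1$ in increasing order. Enlarging $U$ by one dimension deletes one jump.

Let $J$ be active and put $a=j_0$. Then $j_1$ is a jump of $F_1$ modulo $F_0^a$, of rank $b$ say. The space $U=F_0^{j_0}+F_1^{j_1}$ has codimension $m=n-a-b$. The indices $j_2,j_3$ are jumps of $F_2,F_3$ modulo $U$, of ranks $c,e$ say. Since $W_J$ has codimension at least two, $c,e\le m-2$.

If we increase $j_2$ or $j_3$ without decreasing the other, the first two lines become dependent, and the index is no longer active. So for fixed $(a,b)$ the active indices have distinct $c$, and $e$ is strictly decreasing in $c$. There are therefore at most $\sum_{a,b\ge0}\max(n-a-b-1,0)=N$ active indices, and $\delta\ge0$.

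If $\delta<v_3$, there are exactly $N$ active indices, so every $(a,b,c,e)$ with sum $n-2$ occurs. The four lines of an active index are distinct. Thus $j_1$ remains a jump when $j_0$ is increased by one, and $j_2,j_3$ remain jumps when $j_0$ or $j_1$ is. So the deleted jump is always the last one, and by induction ranks equal indices. The active $J$ are therefore exactly those with $|J|=n-2$.

It follows that $F_i^{j_i+1}\not\subset W_J$ whenever $|J|\le n-1$. For $|J|\le n-2$, raise the other three indices to reach an active one. For $|J|=n-1$, lower one of them; if they are all zero there is nothing to prove. Hence the quadruple is generic.

Along our sequence, then, the quadruples are eventually generic, and every $z_J$ tends to the cross-ratio of $T$. Translate so that $F_0$, $F_1$ and $F_2^1$ agree with those of $V(T)$. I claim that for generic quadruples normalized in this way, convergence of the cross-ratios to those of a generic normalized quadruple implies convergence to that quadruple.

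This is clear for $n=2$. For $n\ge3$, dividing by the fixed line $F_0^1$ gives normalized generic quadruples in dimension $n-1$, whose cross-ratios are the $z_J$ with $j_0\ge1$. The same applies to $F_1^1$. By induction, $F_i^j+F_0^1$ and $F_i^j+F_1^1$ converge for $i=2,3$. When $j\le n-2$ their limits meet in exactly the required $j$-dimensional subspace, so $F_i^j$ converges. Finally, $F_2^{n-1}$ is determined by $z_{(0,0,n-2,0)}$ and the images of $F_0^1,F_1^1,F_3^1$ in $\mathbb C^n/F_2^{n-2}$, so it converges too. The same holds for $F_3^{n-1}$. ∎

### 2.3 Volume of a representation

A *field* for a flat $H$-bundle assigns to each point a probability measure on the flags of the fiber. No continuity is required. For $\rho\colon\Gamma\to H$, a field is an equivariant map $\varphi\colon\mathbb H^3\to\mathrm{Prob}(\mathcal F)$.

Transport the measures at the vertices of a singular 3-simplex to one fiber and apply $B$. This gives a bounded singular cocycle $B_\varphi$, whose class is the pullback of the Borel class and does not depend on $\varphi$. On a closed oriented 3-manifold, its value on the fundamental class is the *volume* of the bundle. By the rigidity of the Cheeger–Simons classes [CS], this volume is constant in smooth families of flat bundles.

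Suppose $\partial M$ consists of tori. Since $\mathbb Z^2$ is amenable, we can take $\varphi$ constant on each component of the preimage of a neighborhood of the cusps. Then $B_\varphi$ has compact support, because $B$ is alternating. The number $\mathrm{vol}(\rho)=\langle B_\varphi,[M]\rangle$ is the volume of [BBI].

For general $M$, let $\rho,\rho'$ agree on $\partial M$, and fix a gluing. Choose fields $\varphi,\varphi'$ that correspond under the gluing on a collar of $\partial M$, and put
$$v(\rho,\rho')=\langle B_\varphi-B_{\varphi'},[M]\rangle .$$
This is the volume of the glued bundle on the double of $M$. So it is independent of the fields, and it is constant when $\rho$, $\rho'$ and the gluing vary smoothly. Composing gluings gives
$$v(\rho,\rho')+v(\rho',\rho'')=v(\rho,\rho'').\tag{2}$$

### 2.4 Smearing

Fix a $\Gamma$-invariant set $Y\subset\mathbb H^3$ that is locally finite in the quotient, and an equivariant Borel retraction $b\colon\mathbb H^3\to Y$ moving points at most distance $1$. From now on all fields satisfy $\varphi=\varphi\circ b$.

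Let $o=(0,1)$ in the upper half-space, with stabilizer $K=\mathrm{PSU}(2)$. Normalize Haar measure on $G$ so that it projects to volume under $g\mapsto go$.

Let $q$ be the center of $T$. For $L\ge1$, let $p_i$ be the point at distance $L$ from $q$ in the direction of $\xi_i$. Let $y=(y_0,\dots,y_3)$ consist of independent uniform points of the balls of radius $R$ about the $p_i$. Here $R$ is a universal constant, chosen in Section 4. The expected signed volume $w_L$ of the straight simplex on $y$ tends to $v_3$ as $L\to\infty$.

**Lemma 2.3.** *Let $c$ be a $\Gamma$-invariant alternating cocycle on $Y^4$. Suppose there is a compact $C\subset\Gamma\backslash\mathbb H^3$ such that $c$ vanishes on quadruples lying in one component of the preimage of the complement of $C$. Then*
$$\int_{\Gamma\backslash G}\mathbb E\,c(b(gy))\,dg=w_L\,\langle c,[M]\rangle .$$

*Proof.* Let $\tau$ be the reflection that exchanges $\xi_0$ and $\xi_1$ and fixes $\xi_2,\xi_3$. For fixed $y$, integrate over $g\in\Gamma\backslash G$ the straight simplex on $gy$ minus the straight simplex on $g\tau y$. The faces cancel, because any labelled triangle is carried to its mirror image by an element of $G$. We obtain a locally finite measure cycle, on which a compactly supported 3-form $\alpha$ takes the value $2\,\mathrm{vol}(y)\int\alpha$.

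Moving the vertices by $b$ is a chain homotopy of bounded displacement. It produces an ordinary locally finite cycle, which therefore represents $2\,\mathrm{vol}(y)[M]$. Evaluate $c$ on this cycle and take expectations. The quadruple $(\tau y_1,\tau y_0,\tau y_2,\tau y_3)$ has the same law as $y$, and $c$ is alternating, so the two halves contribute equally. ∎

### 2.5 Representations near the geometric one

**Lemma 2.4.** *Two representations that are sufficiently close to $\iota$ and agree on $\partial M$ are conjugate.*

*Proof.* Otherwise there are nonconjugate $\rho_k,\rho'_k\to\iota$ that agree on $\partial M$. Use generators to embed $\mathrm{Hom}(\Gamma,H)$ in a power of $H$ with a right-invariant metric. Replace $\rho_k'$ by its conjugate nearest to $\rho_k$, at distance $t_k>0$. Along a subsequence, $t_k^{-1}\log(\rho_k'\rho_k^{-1})$ converges to a nonzero cocycle $u$ orthogonal to the coboundaries.

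I claim that on each boundary component the conjugating element can be chosen within $O(t_k)$ of the identity. In genus at least two this holds because $H$ acts freely and properly on good representations.

On a torus $S$, lift $\rho_k(\gamma_S)$ and $\rho_k'(\gamma_S)$ to matrices $A,A'\in\mathrm{SL}_n\mathbb C$ near the unipotent lift of $\iota(\gamma_S)$. All their eigenvalues are near $1$, so they are conjugate as matrices. Let $e$ be a cyclic vector for that unipotent. The matrix sending $A^je$ to $(A')^je$ for $0\le j<n$ conjugates $A$ to $A'$, and it is $1+O(t_k)$. The centralizer of $\rho_k(\gamma_S)$ in $H$ consists of polynomials in $A$, so it is abelian and contains $\rho_k(\pi_1S)$. Hence any element conjugating $A$ to $A'$ conjugates the whole restriction. This proves the claim.

It follows that $u$ is a coboundary on every boundary component, contradicting (1). ∎

## 3. Degrees of maps of character varieties

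**Theorem 3.1.** *If $\partial M\ne\emptyset$, then $i^*\colon X_n^0(M)\to X_n(\partial M)$ is a birational isomorphism onto its image.*

*Proof, assuming Theorem 4.1.* Let $X^\circ\subset X_n^0(M)$ be the Zariski open set of characters of good representations $\rho$ such that:

- $\rho$ is good on each boundary component of genus at least two;
- for each torus $S$, no two of the $n$ eigenvalues of $\rho(\gamma_S)$ have an $n$th root of unity as their ratio.

This set is nonempty. By the hyperbolic Dehn filling theorem ([Th], and [Br] in infinite volume), the inclusion of $\Gamma$ is a limit of representations into $G$ for which every $\gamma_S$ is loxodromic. Their composites with $\pi$ eventually have characters in $X^\circ$.

On $X^\circ$, the centralizer of $\rho(\gamma_S)$ is a maximal torus containing $\rho(\pi_1S)$. So all boundary restrictions are semisimple, and two points of $X^\circ$ with the same image under $i^*$ agree on $\partial M$. The possible gluings form a connected set that varies smoothly with the representations. Therefore $v(\chi,\chi')$ is well defined for such pairs of characters, and it is constant along smooth paths of pairs.

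By Lemma 2.4, $i^*$ is generically finite, of degree $d$ say. Choose a smooth dense Zariski open subset $U$ of the image whose preimage $X_U$ lies in $X^\circ$ and is a $d$-sheeted covering of $U$. For $\chi\in X_U$, let $f(\chi)$ be the average of $v(\chi,\chi')$ over the points $\chi'$ in the fiber of $\chi$. The function $f$ is locally constant, and $X_U$ is connected because it is irreducible. So $f$ is constant. By (2),
$$v(\chi,\chi')=f(\chi)-f(\chi')=0$$
for any two points of one fiber.

Suppose $d>1$. Since $X_U$ is dense, there are $\rho_k\to\iota$ with characters in $X_U$. Choose $\rho_k'$ in the same fiber as $\rho_k$ but not conjugate to it. By Theorem 4.1 we may conjugate so that $\rho_k'\to\iota$. This contradicts Lemma 2.4. ∎

**Corollary 3.2.** *On the component of the $\mathrm{SL}_n\mathbb C$ character variety through a lift of $\iota$, restriction to $\partial M\neq\emptyset$ has degree at most the order of the kernel of*
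$$H^1(M;\mathbb Z/n)\to H^1(\partial M;\mathbb Z/n).$$
*In particular it is birational onto its image when $M$ is a submanifold of an integral homology sphere.*

*Proof.* By Theorem 3.1, two points of a generic fiber have the same projective character, and it lies in $X^\circ$. So they are represented by $\rho$ and $\zeta\rho$, where $\zeta$ is a homomorphism to the $n$th roots of unity. On each boundary component, $\rho$ and $\zeta\rho$ are conjugate by an element that centralizes the projective representation. Such an element is scalar, or lies in the maximal torus containing the image. Thus $\zeta$ is trivial on $\partial M$.

For a submanifold of a homology sphere, $H_1(\partial M)\to H_1(M)$ is onto by Mayer–Vietoris, so the kernel is trivial. ∎

*Remark.* The proof of Theorem 3.1 applies to any irreducible subvariety of $X_n^0(M)$ that contains the character of $\iota$ and meets $X^\circ$. This covers the images in $X_n(M)$ of the geometric components for the symplectic groups, the odd orthogonal groups and $G_2$.

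## 4. Volume rigidity at infinity

**Theorem 4.1.** *Suppose that $\rho_k\to\iota$, that $\rho_k'$ agrees with $\rho_k$ on $\partial M$, and that $\limsup v(\rho_k,\rho_k')\le0$ for some choice of gluings. Then suitable conjugates of the $\rho_k'$ converge to $\iota$.*

Theorem 6.1 provides a finite set $A\subset G$. Put
$$R=4+\max_{a\in A}d(o,aq),\qquad r=1+\max_{a\in A}d(o,ao).$$
For a field $\varphi$ and $L\ge1$, define
$$e_L(g)=\mathbb E\,\delta\big(\varphi(gy_0),\dots,\varphi(gy_3)\big),\qquad E_L(x)=\int_{d(go,x)\le r}e_L(g)\,dg .$$
Both functions are nonnegative and $\Gamma$-invariant. Theorems 4.1 and 5.1 both come from the following criterion.

**Proposition 4.2.** *There is $\epsilon_n'>0$, depending only on $n$, with the following property. Let $\tilde C\subset\mathbb H^3$ be nonempty, path-connected and $\Gamma$-invariant. For a representation $\rho$ with a field $\varphi$ and a number $L\ge1$, put $\epsilon=\sup_{\tilde C}E_L$.*

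1. *If $\epsilon\le\epsilon_n'$, a conjugate of $\rho$ lies in a compact set depending only on $n$, $\Gamma$ and $\tilde C$.*
2. *As $\epsilon\to0$, suitable conjugates of $\rho$ converge to $\iota$, uniformly in $\varphi$ and $L$.*

I first deduce the theorem from the proposition.

*Proof of Theorem 4.1.* Let $C$ be the complement in $M$ of an open collar of $\partial M$. Its preimage $\tilde C$ is path-connected.

For $x\in Y$ let $\nu_x$ be the visual probability measure on $S^2$. Then $\varphi_\infty(x)=V_*\nu_x$ is a field for $\iota$. Define a field $\varphi_k$ for $\rho_k$ by letting it equal $\varphi_\infty$ on a fixed set of orbit representatives of $Y$. Then $\varphi_k\to\varphi_\infty$ weakly at each point. Define a field $\varphi_k'$ for $\rho_k'$ by transporting $\varphi_k$ by the gluing outside $\tilde C$, and by any equivariant choice on $Y\cap\tilde C$. Denote the three corresponding functions $e_L$ by $e_L^\infty$, $e_L^k$ and $e_L'^k$.

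Fix $\ell$ larger than $R+2$, and larger than $r+d(o,[p_0,p_1])$ for all $L\geq1$. Let $Z_L\subset\Gamma\backslash G$ be the compact set of $g$ for which one of the six segments $g[p_i,p_j]$ comes within $\ell$ of $\tilde C$. Each segment lies within distance $1$ of a set of $O(L)$ of its points. So $Z_L$ has measure $O(L)$.

If $g\notin Z_L$, the segments joining the points $b(gy_i)$ miss $\tilde C$, by convexity of the distance function. These four points then lie in one component of the complement of $\tilde C$, where $\varphi_k$ and $\varphi_k'$ differ by a single element of $H$. Applying Lemma 2.3 to $B_{\varphi_k}-B_{\varphi_k'}$ gives
$$\int_{Z_L}e_L'^k=\int_{Z_L}e_L^k+w_L\,v(\rho_k,\rho_k').\tag{3}$$

Next I estimate $e_L^\infty$. The point $g^{-1}b(gy_i)$ is within $R+1$ of $p_i$. So its visual measure gives mass $O(e^{-L})$ to the complement of the disc about $\xi_i$ of angular radius $e^{-L/2}$, as seen from $q$. Since $D$ is bounded, and smooth near $T$, we get $e_L^\infty=O(e^{-L/2})$ uniformly in $g$.

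For fixed $L$, only finitely many $\Gamma$-orbits of quadruples in $Y$ occur over $Z_L$. The measures $\nu_x$ have no atoms, and $B$ is continuous at generic quadruples. Hence $\int_{Z_L}e_L^k\to\int_{Z_L}e_L^\infty$. For large $L$ we have $w_L>0$, and (3) gives
$$\limsup_{k\to\infty}\int_{Z_L}e_L'^k=O(Le^{-L/2}).$$
We can therefore choose $L_k\to\infty$ so slowly that $\int_{Z_{L_k}}e_{L_k}'^k\to0$.

For $x\in\tilde C$, the set $\{g:d(go,x)\le r\}$ maps into $Z_L$, by the choice of $\ell$. It does so with bounded multiplicity, since $C$ is compact. So for the fields $\varphi_k'$ we have $\sup_{\tilde C}E_{L_k}\to0$, and Proposition 4.2(2) applies. ∎

It remains to prove Proposition 4.2. Let $x_L(\xi)$ be the point at distance $L$ from $o$ in the direction of $\xi$. The distance between asymptotic rays is nonincreasing, so for $a\in G$,
$$d\big(ax_L(\xi),x_L(a\xi)\big)\le d(o,ao),\qquad d\big(ap_i,x_L(a\xi_i)\big)\le d(o,aq).\tag{4}$$

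For $g\in G$ and $\xi\in S^2$, let $\Phi_g(\xi)$ be the average of $\varphi$ over the ball of radius $4$ about $gx_L(\xi)$. Say that $h\in H$ is an *$\eta$-normalizer at $g$* if
$$\int_{S^2}\int_{\mathcal F}\mathrm{dist}\big(hF,V(\xi)\big)\,d\Phi_g(\xi)(F)\,d\xi<\eta .$$
If $h$ is one at $g$, then $h\rho(\gamma)^{-1}$ is one at $\gamma g$. The constants in the next two lemmas depend only on $n$ and the quantities named in them.

**Lemma 4.3.** *For each $\eta>0$ there is $\epsilon>0$ such that, whenever $E_L(x)\le\epsilon$, there is an $\eta$-normalizer at some $g$ with $d(go,x)\le1$.*

**Lemma 4.4.** *For each neighborhood $O$ of $1\in H$ there is $\eta>0$ with the following property. If $h$ and $h'$ are $\eta$-normalizers at $g$ and $ga$, where $d(o,ao)\le3$, then $hh'^{-1}\in\pi(a)O$.*

*Proof of Proposition 4.2.* Fix a compact neighborhood $O$ of $1$. Take $\eta$ from Lemma 4.4, and then $\epsilon_n'$ from Lemma 4.3.

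Fix $x_0\in\tilde C$. For each $\gamma$ in a finite generating set of $\Gamma$, fix a chain $x_0,\dots,x_m=\gamma x_0$ in $\tilde C$ with steps of length at most $1$. Lemma 4.3 gives normalizers $h_j$ at elements $g_j$ with $d(g_jo,x_j)\le1$. We use the same $g_0$ and $h_0$ for all generators, and we take $g_m=\gamma g_0$ and $h_m=h_0\rho(\gamma)^{-1}$. Put $a_j=g_{j-1}^{-1}g_j$. By Lemma 4.4,
$$h_0\,\rho(\gamma)\,h_0^{-1}=\prod_{j=1}^m h_{j-1}h_j^{-1}\in\pi(a_1)O\cdots\pi(a_m)O .$$
The $a_j$ lie in a fixed compact set, which proves (1).

As $\epsilon\to0$ we may shrink $O$ to $\{1\}$. Since $a_1\cdots a_m=g_0^{-1}\gamma g_0$ and $g_0$ stays bounded, the conjugate of $\rho$ by $\pi(g_0)h_0$ tends to $\iota$. ∎

*Proof of Lemma 4.3.* Let $a\in A$ and $\kappa\in K$. By (4), the ball of radius $4$ about $gx_L(\kappa a\xi_i)$ lies in the ball of radius $R$ about $g\kappa ap_i$. Since $\delta\ge0$,
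$$\delta\big(\Phi_g(\kappa aT)\big)\le c_1\,e_L(g\kappa a),$$
where $c_1$ is the fourth power of the ratio of the volumes of these balls.

Integrate over $\kappa\in K$ and over the $g$ with $d(go,x)\le1$. This set of $g$ is invariant under right multiplication by $K$, so the right side integrates to at most $c_1E_L(x)$. Hence for some such $g$,
$$\sum_{a\in A}\int_K\delta\big(\Phi_g(\kappa aT)\big)\,d\kappa\le c_2\,E_L(x),$$
with $c_2$ universal. Now apply Theorem 6.1 to $\Phi_g$. ∎

*Proof of Lemma 4.4.* Let $\Psi(\xi)$ be the average of $\varphi$ over the unit ball about $gax_L(\xi)$. By (4), $\Psi(\xi)$ is bounded above by a universal multiple of each of $\Phi_{ga}(\xi)$ and $\Phi_g(a\xi)$. The map $a$ distorts spherical measure by a bounded factor.

Take $\xi$ uniformly at random and $F$ with law $\Psi(\xi)$. If $\eta$ is small, then with probability close to $1$ the flag $h'F$ is close to $V(\xi)$, and $hF$ is close to $\pi(a)V(\xi)$. We can therefore find such pairs $(\xi,F)$ with $\xi$ in each of three fixed disjoint closed discs. Apply Lemma 2.1 to the three flags $h'F$ and the element $\pi(a)^{-1}hh'^{-1}$. By compactness of the discs, this element tends to $1$ uniformly as $\eta\to0$. ∎

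## 5. The gap at ideal points

**Theorem 5.1.** *For each $n\ge2$ there is $\epsilon_n>0$ such that, for every $M$ of finite volume, the representations with $\mathrm{vol}(\rho)\ge N\,\mathrm{vol}(M)-\epsilon_n$ can be conjugated into one compact set. If $\mathrm{vol}(\rho_k)\to N\,\mathrm{vol}(M)$, then suitable conjugates of the $\rho_k$ converge to $\iota$.*

*Proof.* Let $\tilde C$ be the preimage of the thick part of $M$, for a fixed small Margulis constant. It is the complement in $\mathbb H^3$ of horoballs and tubes with disjoint closures, so it is nonempty and path-connected. By a packing argument, for $x\in\tilde C$ the set $\{g:d(go,x)\le r\}$ maps to $\Gamma\backslash G$ with multiplicity at most a universal constant $m$.

Choose a field for $\rho$ that is constant on the cusp horoballs, as in Section 2.3. By Lemma 2.3,
$$\int_{\Gamma\backslash G}e_L=Nv_3\,\mathrm{vol}(M)-w_L\,\mathrm{vol}(\rho).$$
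Hence
$$\limsup_{L\to\infty}\ \sup_{\tilde C}E_L\ \le\ m\,v_3\big(N\,\mathrm{vol}(M)-\mathrm{vol}(\rho)\big).$$
We are free to choose $L$ depending on $M$ and $\rho$. Both statements now follow from Proposition 4.2, with $\epsilon_n=\epsilon_n'/(2mv_3)$. ∎

**Corollary 5.2.** *Let $M$ have finite volume. If the characters of $\rho_k$ leave every compact subset of $X_n(M)$, for instance by tending to an ideal point of a curve, then*
$$\limsup\mathrm{vol}(\rho_k)\le N\,\mathrm{vol}(M)-\epsilon_n .$$

*Remark.* The constant $\epsilon_n$ is not explicit, because the proof uses compactness arguments and the spectral gap below.

## 6. Proof of the stability theorem

The proof of volume rigidity in [D, §6] ends by showing that a measurable map of $S^2$ which preserves almost all regular ideal tetrahedra is a Möbius map. The following is an approximate version of that statement, with values in flags.

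**Theorem 6.1.** *There is a finite set $A\subset G$ with the following property. Let $\Phi_k\colon S^2\to\mathrm{Prob}(\mathcal F)$ be Borel maps such that*
$$\int_K\delta\big(\Phi_k(\kappa aT)\big)\,d\kappa\to0\qquad\text{for each }a\in A .$$
*Then there are $h_k\in H$ such that*
$$\int_{S^2}\int_{\mathcal F}\mathrm{dist}\big(h_kF,V(\xi)\big)\,d\Phi_k(\xi)(F)\,d\xi\to0 .$$

*Proof.* The group $\Lambda=K\cap\mathrm{PGL}_2(\mathbb Q(\omega))$ is dense in $K$. Indeed, it contains the classes of all nonzero matrices $\left(\begin{smallmatrix}s&t\\-\bar t&\bar s\end{smallmatrix}\right)$ with $s,t\in\mathbb Q(\omega)$. Its torsion elements have bounded order, so they are nowhere dense.

Choose $\lambda_1,\lambda_2\in\Lambda$ of infinite order and with distinct axes, such that neither $\lambda_jT$ shares a vertex with $T$. They generate a dense subgroup of $K$, and they lift to elements of $\mathrm{SU}(2)$ with algebraic entries.

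Bourgain and Gamburd [BG] proved that finitely many elements of $\mathrm{SU}(2)$ with algebraic entries that generate a dense subgroup have a spectral gap on $L^2(\mathrm{SU}(2))$. So there is a constant $c$ such that every square integrable map $U$ from $K$ to a Hilbert space, with mean $\bar U$, satisfies
$$\int_K\|U-\bar U\|^2\le c\sum_{j=1}^2\int_K\|U(\kappa\lambda_j)-U(\kappa)\|^2\,d\kappa .\tag{5}$$

Reflections in the faces of $T$ generate a tessellation of $\mathbb H^3$ by regular ideal tetrahedra. This tessellation is invariant under $\mathrm{PGL}_2(\mathbb Z[\omega])$, and its vertex set is $\mathbb P^1(\mathbb Q(\omega))$; see [Ha]. Choose a finite family of tiles that contains $T$, is connected through faces, and has the vertices of $\lambda_1T$ and $\lambda_2T$ among its set $P$ of vertices. Order each tile positively and write it as $aT$. Let $A$ be the set of these elements $a$.

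For each $k$, pick $\kappa\in K$ uniformly. Then pick independent flags $F_p$, for $p\in P$, with laws $\Phi_k(\kappa p)$. By hypothesis, the deficiency of the four flags on each tile tends to $0$ in probability.

Put $\lambda_0=1$. For $j=0,1,2$, let $h^{(j)}\in H$ be the element carrying the frame of $(F_{\lambda_j\xi_i})_{i=0,1,2}$ to the frame of $(V(\kappa\lambda_j\xi_i))_{i=0,1,2}$. Put $h^{(j)}=1$ if the first frame is undefined. The proof has three steps, in which all limits are taken as $k\to\infty$.

*Claim 1.* In probability, $\mathrm{dist}(h^{(0)}F_p,V(\kappa p))\to0$ for all $p\in P$, and $h^{(j)}(h^{(0)})^{-1}\to1$ for $j=1,2$.

*Claim 2.* If $h$ and $h'$ are independent copies of $h^{(0)}$, then $h'h^{-1}\to1$ in probability.

*Claim 3.* There are nonrandom $h_k\in H$ with $h_k(h^{(0)})^{-1}\to1$ in probability.

By Claims 1 and 3, $\mathrm{dist}(h_kF_{\xi_0},V(\kappa\xi_0))\to0$ in probability. Since $\kappa\xi_0$ is uniform on $S^2$ and the distance is bounded, this is the conclusion of the theorem.

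*Proof of Claim 1.* It suffices to prove the same statement for a deterministic sequence of configurations whose deficiencies on all the tiles tend to $0$. Since $K$ is compact, we may translate by $\pi(\kappa)^{-1}$ and assume $\kappa=1$.

By Lemma 2.2 and the equivariance of $V$, each tile has a sequence of elements of $H$ that carries its four flags toward the $V$-images of its vertices. Adjacent tiles share three flags. So by Lemma 2.1 the ratio of their two sequences tends to $1$. The family is finite and connected, so the sequence for $T$ works for every $p\in P$ at once. Frames vary continuously, so the ratio of each $h^{(j)}$ to this sequence also tends to $1$. This proves the claim.

*Proof of Claim 2.* Let $\Theta_\kappa$ be the law of $h^{(0)}$ given $\kappa$. By construction, the law of $h^{(j)}$ given $\kappa$ is $\Theta_{\kappa\lambda_j}$. For $j=1,2$, the elements $h^{(0)}$ and $h^{(j)}$ are independent given $\kappa$, because $T$ and $\lambda_jT$ share no vertex.

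Fix a compact neighborhood $O$ of $1\in H$. Let $u(h)\in L^2(H)$ be the indicator function of $Oh$, scaled to have norm one. The inner product $\langle u(h),u(h')\rangle$ lies in $[0,1]$ and depends only on $h'h^{-1}$. It tends to $1$ as $h'h^{-1}\to1$, and it vanishes unless $h'h^{-1}\in O^{-1}O$.

Put $U(\kappa)=\int u\,d\Theta_\kappa$, so that $\|U\|\le1$. By Claim 1, for $j=1,2$,
$$\int_K\langle U(\kappa),U(\kappa\lambda_j)\rangle\,d\kappa=\mathbb E\,\langle u(h^{(0)}),u(h^{(j)})\rangle\to1 .$$
So $\int_K\|U\|^2\to1$, and the right side of (5) tends to $0$. It follows that $\|\bar U\|^2\to1$. On the other hand,
$$\|\bar U\|^2=\mathbb E\,\langle u(h),u(h')\rangle\le\mathrm{Pr}\big(h'h^{-1}\in O^{-1}O\big).$$
Since $O$ was arbitrary, the claim follows.

*Proof of Claim 3.* By Claim 2 there are neighborhoods $O_k$ shrinking to $\{1\}$ with $\mathrm{Pr}(h'h^{-1}\in O_k)\to1$. By Fubini's theorem, some value $h_k$ of $h'$ gives a conditional probability at least this large. ∎

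## References

[AV] I. Agol and F. Vargas Pallete, *Peripheral birationality for 3-dimensional convex co-compact $PSL_2\mathbb C$ varieties*, arXiv preprint (2022).

[BG] J. Bourgain and A. Gamburd, *A spectral gap theorem in $SU(d)$*, J. Eur. Math. Soc. 14 (2012).

[BIS] R. Boutonnet, A. Ioana and A. Salehi Golsefidy, *Local spectral gap in simple Lie groups and applications*, Invent. Math. 208 (2017).

[Br] K. Bromberg, *Hyperbolic cone-manifolds, short geodesics, and Schwarzian derivatives*, J. Amer. Math. Soc. 17 (2004).

[BBI] M. Bucher, M. Burger and A. Iozzi, *The bounded Borel class and 3-manifold groups*, Duke Math. J. 167 (2018).

[CS] J. Cheeger and J. Simons, *Differential characters and geometric invariants*, Lecture Notes in Math. 1167 (1985).

[D] N. M. Dunfield, *Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds*, Invent. Math. 136 (1999).

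[FS] S. Francaviglia and A. Savini, *Volume rigidity at ideal points of the character variety of hyperbolic 3-manifolds*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).

[Gu] A. Guilloux, *Volume of representations and birationality of peripheral holonomy*, Exp. Math. 27 (2018).

[Ha] A. Hatcher, *Hyperbolic structures of arithmetic type on some link complements*, J. London Math. Soc. 27 (1983).

[JM] D. Johnson and J. Millson, *Deformation spaces associated to compact hyperbolic manifolds*, Progr. Math. 67 (1987).

[KT] B. Klaff and S. Tillmann, *A birationality result for character varieties*, Math. Res. Lett. 23 (2016).

[MP] P. Menal-Ferrer and J. Porti, *Twisted cohomology for hyperbolic three manifolds*, Osaka J. Math. 49 (2012).

[Sa] A. Savini, *Rigidity at infinity for the Borel function of the tetrahedral reflection lattice*, Algebr. Geom. Topol. 23 (2023).

[Th] W. P. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes (1980).
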